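# The Gromov–Lawson–Rosenberg conjecture fails for finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosenberg and Stolz showed that a closed spin manifold with finite fundamental group and vanishing Dirac index acquires a metric of positive scalar curvature after multiplication by enough copies of the Bott manifold. The Gromov–Lawson–Rosenberg conjecture predicts that no Bott factor is needed in dimensions $n\ge5$. We show that this is false for every $n\ge 5$ and every prime $p$, with a finite $p$-group as fundamental group. For odd $p$ the examples also disprove Rosenberg's conjecture on coverings of odd order. The main new ingredient is a Margulis lemma for positive scalar curvature, which we combine with a recent theorem on Urysohn width.

**Contents**

Introduction
1. Heat flow under an integral Ricci bound
2. A bound on ranks
3. Constructions of metrics
4. An obstruction to positive scalar curvature metrics
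5. The conjecture for finite groups

## Introduction

Let $M$ be a smooth, closed, connected spin manifold of dimension $n\ge5$, and let $u\colon M\to B\pi$ classify its universal covering. If $M$ has positive scalar curvature, then the Rosenberg index $\alpha(M,u)\in KO_n(C^*(\pi))$ vanishes. This paper concerns the converse.

**Question.** Suppose that $\pi$ is finite and $\alpha(M,u)=0$. Does $M$ admit a metric of positive scalar curvature?

The Gromov–Lawson–Rosenberg conjecture says yes. Rosenberg and Stolz [RS, Theorem 4.6] obtained such a metric on $M\times B^j$ for large $j$, where $B$ is the Bott manifold. Stolz extended this to groups with injective Baum–Connes map [St2], and Ma, Wang, Xie, Yu and Zhu have characterized stable existence for all groups [MWXYZ].

Without Bott factors, the answer is yes for the trivial group [St1], for groups with periodic cohomology [BGS], and for many manifolds with abelian fundamental group [BR] (see also [Ha]). The known counterexamples [Sc], [DSS] have infinite fundamental group. The recent obstructions of [O3] and [MWXYZ] give nothing beyond $\alpha$ for finite groups. We show that the answer is no.

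**Main Theorem.** *For every $n\ge5$ and every prime $p$ there is a closed, stably parallelizable $n$-manifold $M$ whose fundamental group is a finite $p$-group, such that $\alpha(M,u)=0$ and $M$ has no metric of positive scalar curvature.*

The idea is to enlarge a given metric as long as this raises the bottom of the spectrum of $-4\Delta+\mathrm{Scal}$. When this stops working, the weighted Ricci curvature is almost nonnegative in an $L^1$ sense. Sections 1 and 2 show that this weak condition bounds the rank of the group generated by short loops. Section 3 deduces a Margulis lemma (Theorem 3.4), and Sections 4 and 5 draw the topological consequences.

Apart from classical results we use one theorem from a recent preprint, the width theorem of [O1]. It is stated as Theorem 4.1. Sections 1–3 do not depend on it.

## 1. Heat flow under an integral Ricci bound

For a metric $g$ and a smooth measure $\mu=e^{-f}d\mathrm{vol}_g$ on a closed $n$-manifold, put
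$$\mathrm{Ric}_\mu=\mathrm{Ric}+\nabla^2f,\qquad S(g,\mu)=\mathrm{Scal}+2\Delta f-|\nabla f|^2 .$$
We write $\operatorname{div}$ for the divergence with respect to $\mu$, and set $\mathcal L=\operatorname{div}\nabla$ and $P_t=e^{t\mathcal L}$. Let $\kappa\ge0$ be the least function with $\mathrm{Ric}_\mu\ge-\kappa g$. If $\mu$ is a probability measure, we call $\int\kappa\,d\mu$ the *defect* of $(g,\mu)$.

Defect zero gives the Bakry–Émery estimate $|\nabla P_t\varphi|\le P_t|\nabla\varphi|$. The estimate is stable in the following sense.

**1.1 Lemma.** *Suppose the defect is at most $\varepsilon\in(0,1]$. For Lipschitz $\varphi$ with $|\varphi|\le1$ and any integer $m\ge1$,*
$$\big\|(|\nabla P_t\varphi|-P_t|\nabla\varphi|)_+\big\|_2\le \frac Cm\|\nabla\varphi\|_2+C(t,m)\,\varepsilon^{1/6}.$$
*The constants do not depend on the manifold, and $C(t,m)$ is locally bounded in $t>0$.*

*Proof.* We may assume $\varphi$ smooth. Let $\tau=t/m$ and $R=(1-\tau\mathcal L)^{-1}$. The spectral theorem gives $\|R^m-P_t\|\le C/m$, both in $L^2$ and in the energy seminorm. So it suffices to show that $e=(|\nabla R\varphi|-R|\nabla\varphi|)_+$ satisfies $\|e\|_2\le C\varepsilon^{1/6}$, with $C$ depending on $\tau$.

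We compare $R\varphi$ with the solution of an equation whose flux is essentially bounded. Let $1\le K\le\varepsilon^{-1/2}$. For small $\iota>0$ choose a smooth $\psi$ with $\psi(s)=s$ on $[0,K]$, $\iota\le\psi'\le1$ and $\psi(s)\le2K+\iota s$. The uniformly elliptic variational equation
$$v-\tau\operatorname{div}V=\varphi,\qquad V=\psi(w)\nabla v/w,\quad w=|\nabla v|,$$
has a smooth solution with $|v|\le1$. Testing with $v$ gives $\int\psi(w)w\le1/\tau$. Hence $\mu\{w\ge K/2\}\le C/K^2$, and $\int\kappa|V|^2\le9$ if $\iota$ is small enough.

Now $\nabla V$ is the product of a positive symmetric matrix with $\nabla^2v$. So $\operatorname{tr}(\nabla V\circ\nabla V)$ is nonnegative, and it equals $|\nabla^2v|^2$ where $w\le K$. Bochner's formula gives
$$\int_{w\le K}|\nabla^2v|^2\le\int\operatorname{tr}(\nabla V\circ\nabla V)=\int(\operatorname{div}V)^2-\mathrm{Ric}_\mu(V,V)\le C.$$

Let $\chi$ be a cutoff function of $w/K$, equal to $1$ for $w\le K/2$ and to $0$ for $w\ge K$. Then $\int|\nabla\chi|^2\le C/K^2$. Test the difference of the equations for $R\varphi$ and $v$ with $\chi^2(R\varphi-v)$, and test the equation for $R\varphi$ with $(1-\chi)^2R\varphi$. Together these give
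$$\|\nabla R\varphi-\chi\nabla v\|_2\le C/K .$$

Next let $\theta$ be smooth and concave, with $\theta(s)=s$ for $s\le K/2$, $\theta$ constant for $s\ge 0.9K$, and $|\theta''|\le C/K$. On $\{w<K\}$, Bochner's formula gives $w-\tau\mathcal Lw\le|\nabla\varphi|+\tau\kappa w$ weakly. Therefore, on the whole manifold,
$$(1-\tau\mathcal L)\theta(w)\le|\nabla\varphi|+K1_{w\ge K/2}+\tau K\kappa+CK^{-1}|\nabla^2v|^21_{w\le K}.$$
The last three terms have $L^1$ norm at most $C/K$. Applying $R$ and using the previous estimate, we obtain
$$\|e\|_1\le C/K,\qquad\|(e-K)_+\|_2\le C/K.$$
Use the first bound with $K=\varepsilon^{-1/2}$ and the second with $K=\varepsilon^{-1/6}$. ∎

Now take a sequence $(g_i,\mu_i)$ on a closed $n$-manifold $X$, not necessarily connected, with defects tending to zero. Let $(\Omega,\mu)$ be the ultraproduct probability space (Loeb space) for a nonprincipal ultrafilter. Elements of $L^\infty(\Omega)$ are uniformly bounded sequences of Borel functions, modulo sequences tending to zero in $L^2$ along the ultrafilter. The operators $P_t$ induce a symmetric Markov semigroup on $\Omega$, which is norm continuous on $L^2$ for $t>0$.

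An *$L$-Lipschitz function* on $\Omega$ will mean a uniformly bounded sequence $u=(u_i)$ of Lipschitz functions with $\|(|\nabla u_i|-L)_+\|_2\to0$. Using Borel orthonormal frames, it has a gradient $\nabla u\in L^\infty(\Omega;\mathbb R^n)$. We write $\operatorname{Cov}_t(\varphi,\psi)=P_t(\varphi\psi)-P_t\varphi\,P_t\psi$ and $\operatorname{Var}_t\varphi=\operatorname{Cov}_t(\varphi,\varphi)$.

Pointwise statements on $\Omega$ hold almost everywhere. An inequality that depends continuously on finitely many real parameters holds for all of them simultaneously, so the parameters may depend on the point. Likewise, for any finite list of functions under discussion, $P_t(\cdot)(x)$ defines their joint law $\nu_{x,t}$. We use it to measure sets defined by these functions.

**1.2 Proposition.** *Let $u$ be Lipschitz and $\varphi$ bounded on $\Omega$.*

(a) *$|\nabla P_tu|\le P_t|\nabla u|$ and $\operatorname{Var}_tu\le2tP_t|\nabla u|^2$.*

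(b) *$P_t\varphi$ is Lipschitz, and $2t|\nabla P_t\varphi|^2\le\operatorname{Var}_t\varphi$.*

(c) *For a finite partition of unity $(\zeta_a)$, we have $\sum_a|\nabla P_t\zeta_a|^2/P_t\zeta_a\le n/2t$.*

(d) *If $0<\mathrm{const}\le\varphi\le1$, then $(1-\log P_t\varphi)^{1/2}$ is $(2\sqrt t)^{-1}$-Lipschitz.*

(e) *For finitely many $1$-Lipschitz functions $u_a$, we have $\int\max_a|u_a-P_tu_a(x)|\,d\nu_{x,t}\le\sqrt{8nt}$.*

Parts (a), (b) and (d) follow by the usual semigroup arguments [BGL]. Part (e) is analogous to Bamler's variance bound [Ba].

*Proof.* The first part of (a) is Lemma 1.1. On each manifold of the sequence,
$$\operatorname{Cov}_t(\varphi,\psi)=2\int_0^tP_{t-s}\langle\nabla P_s\varphi,\nabla P_s\psi\rangle\,ds,$$
$$P_t(\varphi\log\varphi)-P_t\varphi\log P_t\varphi=\int_0^tP_{t-s}\frac{|\nabla P_s\varphi|^2}{P_s\varphi}\,ds .$$
If $\psi$ is Lipschitz, the first integrand is $O(s^{-1/2})$ in $L^1$, so the first identity passes to $\Omega$. This gives the rest of (a).

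For (b) and (d), restrict the integrals to a compact subinterval of $(0,t)$, apply Cauchy–Schwarz and Lemma 1.1, and then enlarge the subinterval. This yields (b), and also $t|\nabla\log P_t\varphi|^2\le-\log P_t\varphi$, which implies (d).

By (b), $2t(\sum c_a\partial_\xi P_t\zeta_a)^2\le\sum c_a^2P_t\zeta_a$ for each unit vector $\xi$ and all numbers $c_a$. Optimizing over $c_a$ and summing over a basis gives (c).

For (e), close the family under sign change and fix numbers $c_a$. Let $(\zeta_a)$ be the indicator functions of a partition according to which $u_a-c_a$ is largest. By (c), $\sum|\nabla P_s\zeta_a|\le\sqrt{n/2s}$. Hence
$$P_t\max_a(u_a-c_a)-\max_a(P_tu_a-c_a)\le\sum_a\operatorname{Cov}_t(\zeta_a,u_a)\le2\int_0^t\sqrt{n/2s}\,ds=\sqrt{8nt}.$$
Now put $c_a=P_tu_a(x)$. ∎

## 2. A bound on ranks

Fix a prime $p$, a closed connected Riemannian $n$-manifold $(M,g_0)$, and a homomorphism from $\pi_1M$ to a finite group $G$. Let $X\to M$ be the associated $G$-covering. Given an integer $k$, call a subgroup $H\subset G$ *large* if $\dim\operatorname{Hom}(H,\mathbb F_p)>k$.

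For a vector $y$ in an orthogonal representation of $G$, let $a(y)$ be its distance from the set of vectors fixed by some large subgroup, and put
$$\Phi(y)=\big(\tfrac12-a(y)\big)_+^2 .$$
We have $a(y\oplus y')^2\ge a(y)^2+a(y')^2$, and $\Phi$ is a convex decreasing function of $a^2$. Hence
$$\Phi\Big(\bigoplus\sqrt{t_j}\,y_j\Big)\le\sum t_j\Phi(y_j)\qquad\text{if } t_j\ge0,\ \sum t_j=1.\tag{2.1}$$
A *section* is a smooth equivariant map from $X$ to a finite-dimensional orthogonal representation of $G$.

**2.2 Theorem.** *There is an integer $k=k(n,p)$ with the following property. Given $(M,g_0)$, $X$ and $\theta>0$, there is an $\varepsilon>0$ such that every $(g,\mu)$ on $M$ with $g\ge g_0/2$ and defect at most $\varepsilon$ admits a section $\eta$ with $|\eta|\le1$ and*
$$\int_M\big(|\nabla\eta|^2+\Phi(\eta)\big)\,d\mu\le\theta .$$

The proof occupies this section. Its scheme, in which each new scale of short loops produces a new Euclidean direction, is due to Kapovitch and Wilking [KW]. Their argument needs a pointwise Ricci bound, so we work with Proposition 1.2 instead.

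Take a sequence of counterexamples with defects tending to zero, lift it to $X$, and form $\Omega$. The group $G$ acts on $\Omega$. For $\sigma\in G$ let $D_\sigma(x)\in[0,\infty]$ be the essential supremum of $|u(x)-u(\sigma x)|$ over all $1$-Lipschitz $u$. Then $G_x=\{\sigma:D_\sigma(x)<\infty\}$ is a subgroup. Proposition 1.2(d) gives the Harnack inequality
$$\sqrt{1-\log\nu_{x,t}(A)}\le\sqrt{1-\log\nu_{\sigma x,t}(A)}+D_\sigma(x)/2\sqrt t .\tag{2.3}$$

A finite family $(u_a)$ of $1$-Lipschitz functions, closed under $G$, defines an invariant pseudometric $d(x,y)=\max_a|u_a(x)-u_a(y)|$. Along a suitable increasing sequence of families, $d(x,\sigma x)$ increases to $D_\sigma(x)$. Since $g_i\ge g_0/2$, we may assume that $d(x,\sigma x)$ is bounded away from zero for $\sigma\ne1$. Balls $B(x,r)$ in this section refer to $d$.

Fix a subgroup $H$ with a surjection $H\to\mathbb F_p^r$, and suppose that $\Omega_H=\{x:H\subset G_x\}$ has positive measure. We shall bound $r$. For Lipschitz $\zeta$, the function $\bar\zeta=\zeta1_{\Omega_H}$ satisfies
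$$\iint(\bar\zeta(x)-\bar\zeta(y))^2\,d\nu_{x,t}(y)\,d\mu(x)\le2t\int_{\Omega_H}|\nabla\zeta|^2 .\tag{2.4}$$
Indeed, the spectral theorem gives this inequality for a Lipschitz function on all of $\Omega$. Apply it to $\zeta\cdot(1-\max_{\sigma\in H}d(x,\sigma x)/R)_+$, enlarge the family, and let $R\to\infty$. Taking $\zeta=1$ shows that $P_t1_{\Omega_H}=1_{\Omega_H}$.

Fix a family, and call $x\in\Omega_H$ *saturated* if $D_\sigma(x)\le2d(x,\sigma x)$ for all $\sigma\in H$. The proportion of unsaturated points can be made as small as we like. For $1\le i\le r$, let $\ell_i(x)$ be the least $\ell$ such that the elements $\sigma\in H$ with $d(x,\sigma x)\le\ell$ span a subspace of dimension at least $i$ in $\mathbb F_p^r$. This function is $H$-invariant and $2$-Lipschitz. Let $s_i(x)$ be the power of $2$ with $s_i\le\ell_i<2s_i$.

For rational $T\in(0,1]$, call $x$ *$(i,T)$-regular* if it is saturated and
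$$\nu_{x,Ts^2}\big(B(x,s/10)\big)\ge9/10,\qquad s=s_i(x).$$

**2.5 Lemma.** (a) *The saturated points that are not $(i,T)$-regular have measure at most $C(n)\sqrt T\,\mu(\Omega_H)$.*

(b) *Given $T$ and $K$, there is $m=m(T,K)$ such that $\ell_{i+m}>K\ell_i$ at $(i,T)$-regular points, provided $i+m\le r$.*

(c) *At saturated points, $P_t\ell_i\le2\ell_i+2\sqrt{8nt}$.*

*Proof.* Draw $y$ from $\mu$, and draw $x,x'$ independently from $\nu_{y,t/2}$. By symmetry of the semigroup, $x$ has law $\mu$ and $x'$ has conditional law $\nu_{x,t}$. By 1.2(e),
$$\mathbb E\big[d(x,x')\mid y\big]\le4\sqrt{nt}.\tag{2.6}$$
Let $t=Ts^2$. Let $\zeta$ be a cutoff function of $\ell_i/s$ that equals $1$ where $s_i=s$ and is supported in $A_s=\{s/2\le\ell_i\le4s\}$. Since $\bar\zeta(x)^2\le2\bar\zeta(y)^2+2(\bar\zeta(x)-\bar\zeta(y))^2$, the bounds (2.4) and (2.6) give
$$\mathbb E\big[\bar\zeta(x)^2\min(1,d(x,x')/s)\big]\le C\sqrt T\,\mu(A_s\cap\Omega_H).$$
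The sets $A_s$ have bounded overlap, so Markov's inequality proves (a).

Choose $\sigma_1,\dots,\sigma_r\in H$, independent in $\mathbb F_p^r$, with $d(x,\sigma_jx)=\ell_j(x)$. The points $\sigma_ix,\dots,\sigma_{i+m}x$ have mutual distances at least $\ell_i(x)$, so the balls of radius $s/10$ about them are disjoint. If $\ell_{i+m}\le K\ell_i$, then by (2.3) each ball has $\nu_{x,Ts^2}$-measure at least $c(T,K)>0$. This proves (b).

Since $P_tu_a$ is $1$-Lipschitz,
$$\ell_i(y)\le\max_{j\le i}d(y,\sigma_jy)\le\max_{j\le i}D_{\sigma_j}(x)+2\max_a|u_a(y)-P_tu_a(x)|.$$
Now 1.2(e) gives (c). ∎

For $v=(v_1,\dots,v_j)$, let $\operatorname{Gr}(v)$ be the Gram matrix of the gradients. Say that $x$ is *$(j,L,\delta)$-split at time $t$* if there is an $H$-invariant Lipschitz $v$ with $|\nabla v|\le L$ such that
$$P_t|\operatorname{Gr}(v)-I|(x)<\delta,\qquad|\operatorname{Gr}(P_tv)-I|(x)<\delta .$$
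The set of such points is understood as an essential union over $v$. For $j=0$ every point is split. For $j=n+1$ and $\delta=1/2$ no point is.

Put $\mathfrak M\varphi=\sup_t\frac1t\int_0^tP_s\varphi\,ds$, with $t>0$ rational. For $\varphi\ge0$, the Hopf–Dunford–Schwartz inequality $\mu\{\mathfrak M\varphi\ge c\}\le\|\varphi\|_1/c$ passes from the manifolds to $\Omega$.

**2.7 Lemma.** *Given $n,p,T,L$, there are $\delta,c\in(0,1)$ and $L'$, and for each $\delta'>0$ there is $\gamma>0$, such that the following holds for all $i$ and all $j\le n$. Let $E$ be the set of points $y$ that are $(j+1,L',\delta')$-split at all rational times $t\le\gamma\ell_i(y)^2$. If $x$ is $(i,T)$-regular and $(j,L,\delta)$-split at time $Ts_i(x)^2$, then $\mathfrak M1_E(x)\ge c$.*

*Proof.* After rational approximation of the parameters, all choices depending on $x$ are made from countable sets, so we may treat them as fixed. Rescale so that $s_i(x)=1$, and let $v$ give the splitting. The constants $C,c_1,c_2,c_3$ depend only on $n,p,T,L$.

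*Step 1: a function far from every invariant function.* Choose a homomorphism $\chi\colon H\to\mathbb F_p$ and $\sigma\in H$ such that $\chi$ kills every $h$ with $d(x,hx)<\ell_i(x)$, while $\chi(\sigma)\ne0$ and $d(x,\sigma x)=\ell_i(x)$. Put
$$H'=\ker\chi,\qquad u=\big(\tfrac12-d(\cdot,H'x)\big)_+,\qquad U=B(x,1/10).$$
Then $u$ is $1$-Lipschitz and $H'$-invariant. It is at least $2/5$ on $U$ and vanishes on $\sigma U$. For every $H$-invariant function $F$ we claim
$$\int(u-F)^2\,d\nu_{x,T}\ge c_1 .\tag{2.8}$$
Let $A=\{F\ge1/5\}$. If $\nu_{x,T}(U\setminus A)\ge2/5$, the claim is clear. Otherwise $\nu_{\sigma x,T}(\sigma U\cap A)=\nu_{x,T}(U\cap A)\ge1/2$. Since $D_\sigma(x)\le4$, inequality (2.3) bounds $\nu_{x,T}(\sigma U\cap A)$ from below, and the claim follows.

*Step 2: a new direction.* Put $\tau_0=\min(c_1/16,T/2)$. For a function of $(\tau,y)$, let $\langle\!\langle\cdot\rangle\!\rangle$ denote its integral $\int_{\tau_0}^TP_{T-\tau}(\cdot)(x)\,d\tau$. Sets of pairs $(\tau,y)$ are measured in the same way.

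By 1.2(a), the matrix $P_\tau\operatorname{Gr}(v)-\operatorname{Gr}(P_\tau v)$ is positive semidefinite, and its trace $e_\tau$ satisfies $P_{T-\tau}e_\tau\le e_T$. Hence
$$\langle\!\langle e_\tau+|\operatorname{Gr}(P_\tau v)-I|\rangle\!\rangle\le C\delta .\tag{2.9}$$
By 1.2(b), the bilinear form $\operatorname{Cov}_\tau(\varphi,\psi)-2\tau\langle\nabla P_\tau\varphi,\nabla P_\tau\psi\rangle$ is positive semidefinite. By 1.2(a), its value on each component of $v$ is at most $2\tau e_\tau$. So for $|\varphi|\le1$,
$$\big|\operatorname{Cov}_\tau(\varphi,v)-2\tau\langle\nabla P_\tau\varphi,\nabla P_\tau v\rangle\big|^2\le Ce_\tau .\tag{2.10}$$

Since $\operatorname{Var}_Tv(x)\le C$, the values of $v$ lie in a ball of radius $C$ about $P_Tv(x)$, except with $\nu_{x,T}$-probability $c_1/2$. Cover this ball by $N=N(\beta)$ disjoint cubes of diameter $\beta\le1$, with centers $y_a$. Let $\zeta_a$ be the indicator functions of their preimages under $v$. These functions are $H$-invariant. For $\iota>0$ put
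$$A_a=P_\tau(u\zeta_a),\quad B_a=P_\tau\zeta_a,\quad m_a=\frac{A_a}{B_a+\iota},\quad Z_a=\nabla A_a-m_a\nabla B_a,$$
$$Q_\tau=\sum_a\Big(P_\tau(u^2\zeta_a)-\frac{A_a^2}{B_a+\iota}\Big)=\sum_a\min_{m\in\mathbb R}\Big(P_\tau\big((u-m)^2\zeta_a\big)+\iota m^2\Big).$$
By (2.8), $Q_T(x)\ge c_1/2$. Also $Q_{\tau_0}\le\operatorname{Var}_{\tau_0}u+N\iota\le c_1/4$ for small $\iota$. On the manifolds we have $(\partial_\tau-\mathcal L)Q=2\sum|Z_a|^2/(B_a+\iota)$. Integrating and passing to $\Omega$ gives
$$\Big\langle\!\!\Big\langle\sum_a\frac{|Z_a|^2}{B_a+\iota}\Big\rangle\!\!\Big\rangle\ge\frac{c_1}8 .\tag{2.11}$$

Apply (2.10) to $\varphi=(u-m_a)\zeta_a$, with $m_a$ frozen at the point of evaluation. There $\nabla P_\tau\varphi=Z_a$ and $P_\tau\varphi=\iota m_a$, so $|\operatorname{Cov}_\tau(\varphi,v)|\le\beta B_a+\iota|y_a-P_\tau v|$. Therefore
$$\Big\langle\!\!\Big\langle\sum_a\frac{|\langle Z_a,\nabla P_\tau v\rangle|^2}{B_a+\iota}\Big\rangle\!\!\Big\rangle\le C\big(\beta^2+N\iota+N\delta/\iota\big).$$
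Moreover $|Z_a|\le C$, so by (2.9) the set where $|\operatorname{Gr}(P_\tau v)-I|>1/2$ contributes at most $CN\delta/\iota$ to (2.11).

Choose first $\beta$, then $\iota$, then $\delta$ small. Then half of the lower bound in (2.11) comes from the components of the $Z_a$ perpendicular to $\nabla P_\tau v$, at pairs where $\operatorname{Gr}(P_\tau v)\ge I/2$. So one of the functions $\varphi=u\zeta_a$ or $\varphi=\zeta_a$ has the following property: on a set of such pairs of measure at least $c_2$, the perpendicular component of $\nabla P_\tau\varphi$ has length at least $c_2$.

Decompose $\varphi$ under $H/H'\cong\mathbb Z/p$. We obtain a complex function $z$ with $|z|\le1$, which $H$ multiplies by $p$-th roots of unity, such that $w=(v,\operatorname{Re}z)$ satisfies
$$\operatorname{Gr}(P_\tau w)\ge c_3I$$
on a set $\mathcal G$ of pairs $(\tau,y)$ of measure at least $c_3$. Also $|\nabla P_\tau w|\le C$ for $\tau\ge\tau_0/2$.

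*Step 3: splitting at smaller times.* We remove three subsets from $\mathcal G$, each of measure at most $c_3/6$.

First, by 2.5(c), we may require $\ell_i(y)\le C$.

Second, let $b=P_\tau\operatorname{Re}z$. Applying $\mathcal L-\partial_\tau$ to $(b^2+a^2)^{1/2}$ gives $\langle\!\langle|\nabla b|^21_{|b|<a}\rangle\!\rangle\le Ca$. So we may require $|P_\tau z(y)|\ge a$, for a constant $a>0$ independent of $\delta'$.

Third, let $q_\tau=|\nabla P_\tau(\xi\cdot w)|^2$, where $\xi$ is a coordinate vector or a sum of two. By 1.2(a), for $t\le\gamma_0\le\tau_0/2$,
$$\int\big(q_{\tau-t}-q_\tau(y)\big)^2d\nu_{y,t}\le\big(P_tq_{\tau-t}^2-q_\tau^2\big)(y)\le\big(P_{\gamma_0}q_{\tau-\gamma_0}^2-q_\tau^2\big)(y).$$
The integral $\langle\!\langle\cdot\rangle\!\rangle$ of the last expression telescopes and is at most $C\gamma_0$. So we may require this expression to be at most $C\gamma_0$ for each $\xi$, with a larger $C$.

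Take a remaining pair $(\tau,y)$ and a rational $t\le\gamma_0$. Put $w'=P_{\tau-t}w$ and $\Gamma=\operatorname{Gr}(P_\tau w)(y)$. By polarization,
$$P_t|\operatorname{Gr}(w')-\Gamma|(y)\le C\sqrt{\gamma_0},\qquad\operatorname{Gr}(P_tw')(y)=\Gamma .$$

It remains to make the last component of $w'$ invariant. Let $z_0=P_\tau z(y)$. There is a smooth $\Theta\colon\mathbb C\to\mathbb R$ with $|\nabla\Theta|\le C$, invariant under $p$-th roots of unity, which equals $\operatorname{Re}(\cdot-z_0)$ within distance $a/10p$ of $z_0$. Under $\nu_{y,t}$, the function $P_{\tau-t}z$ has mean $z_0$ and variance at most $Ct$. So replacing the last component by $\Theta(P_{\tau-t}z)$ changes its gradient by a bounded amount on a set of $\nu_{y,t}$-measure at most $C\gamma_0$. By 1.2(a), it changes $\nabla P_tw'(y)$ by at most $C\gamma_0$.

Now multiply by $\Gamma^{-1/2}$. We find that $y$ is $(j+1,L',C\sqrt{\gamma_0})$-split at time $t$, with $L'$ independent of $\gamma_0$. Choose $\gamma_0$ small in terms of $\delta'$, and put $\gamma=\gamma_0/C^2$. Then $\langle\!\langle1_E\rangle\!\rangle\ge c_3/2$, which proves the lemma. ∎

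**2.12 Proposition.** *There is $k=k(n,p)$ such that, for almost every $x$, the group $G_x$ contains no large subgroup.*

*Proof.* Start with $L_0=1$ and $\theta_0=1/4$. For $j=0,\dots,n$, make the following choices in turn.

- Choose $T_j$ so that the proportion in 2.5(a) is at most $\theta_j/2$.
- Let $\delta_j,c_j,L_{j+1}$ be given by Lemma 2.7 for $T_j,L_j$.
- Put $\theta_{j+1}=c_j\theta_j/2$.

Next put $\delta_{n+1}=1/2$, and let $\gamma_j$ correspond to $\delta'=\delta_{j+1}$. Finally set $i_n=1$, $i_j=i_{j+1}+m(T_{j+1},\gamma_j^{-1/2})$ and $k=i_0$. All these numbers depend only on $n$ and $p$.

Suppose $\mu(\Omega_H)>0$ and $r>k$. Choose the family $(u_a)$ so that the unsaturated proportion is at most $\theta_n/2$. Let $R_n$ be the set of $(i_n,T_n)$-regular points. For $j<n$, let $R_j$ be the set of $(i_j,T_j)$-regular points at which $\mathfrak M1_{\Omega_H\setminus R_{j+1}}<c_j$. By the maximal inequality and downward induction, $\mu(\Omega_H\setminus R_j)\le2\theta_j\mu(\Omega_H)$. In particular $\mu(R_0)>0$.

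Suppose a subset of $R_j$ of positive measure is $(j,L_j,\delta_j)$-split at time $T_js_{i_j}^2$. This holds for $j=0$. If $j<n$, then Lemma 2.7 and the definition of $R_j$ show that $E\cap R_{j+1}$ has positive measure. By 2.5(b), on this set $T_{j+1}s_{i_{j+1}}^2\le\gamma_j\ell_{i_j}^2$. So the supposition holds for $j+1$.

For $j=n$, Lemma 2.7 then produces $n+1$ independent vectors in $\mathbb R^n$, which is absurd. ∎

*Proof of Theorem 2.2.* Choose $t$ with $n/8t<\theta/2$, and then a large $R$. Choose the family $(u_a)$ so that, outside a set of measure at most $\theta/2$, we have $d(x,\sigma x)\ge R$ for all $\sigma\notin G_x$. By (2.6), if $R$ is large enough, then $\nu_{x,t}(B(x,R/3))\ge0.99$ outside another set of measure at most $\theta/2$.

Partition $\Omega$ by the unit lattice cubes in which the vector $(u_a)$ takes its values. The group $G$ permutes the indicator functions $\zeta_1,\dots,\zeta_N$ of the pieces. For small $\iota>0$ put
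$$\eta=\Big(\sqrt{(P_t\zeta_b+\iota)/(1+N\iota)}\Big)_{b=1}^N .$$
This map is equivariant and has length one. By 1.2(c), $|\nabla\eta|^2\le n/8t$.

Outside the two exceptional sets, $\langle\eta(x),\eta(\sigma x)\rangle\le1/2$ for every $\sigma\notin G_x$, and so $|\eta(x)-\sigma\eta(x)|\ge1$. By Proposition 2.12, every large subgroup contains such a $\sigma$. Hence $\Phi(\eta(x))=0$ there. Elsewhere $\Phi\le1/4$, so $\int(|\nabla\eta|^2+\Phi(\eta))\,d\mu<\theta$. The same inequality then holds for some member of the sequence, a contradiction. ∎

## 3. Constructions of metrics

From now on $k=k(n,p)$, and $g_0$ has positive scalar curvature. We scale it so that $\mathrm{Scal}\ge4$.

**3.1 Proposition.** *For every $\Lambda\ge1$ there are a metric $g\ge g_0$, a smooth measure $\mu$ and a section $\eta$ with*
$$S(g,\mu)\ge2+\Lambda\big(|\nabla\eta|^2+\Phi(\eta)\big).$$

For the proof we consider smooth triples $(g,q,b)$, consisting of a metric, a symmetric tensor $q\ge0$ and a function $b\ge0$. Put $W=\operatorname{tr}_gq+b$. Let $\lambda$ be the lowest eigenvalue of $-4\Delta+\mathrm{Scal}-W$, and let $\mu=\phi^2d\mathrm{vol}_g$, where $\phi$ is the normalized positive eigenfunction. Then
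$$S(g,\mu)=\lambda+W,\qquad\int\operatorname{tr}\mathrm{Ric}_\mu\,d\mu=\lambda+\int W\,d\mu .$$
By Perelman's variation formula [Pe, §1], the derivative of $\lambda$ in the direction $(h,q',b')$ is
$$\int\big(\langle q-\mathrm{Ric}_\mu,h\rangle-\operatorname{tr}_gq'-b'\big)\,d\mu .$$

We need directions that do not destroy regularity. Fix $\alpha\in(0,1)$ and use $g_0$ to define Hölder norms. For $\rho\le1$, call a triple, or a direction, *$(\rho,C)$-regular* if its first entry has $C^{2,\alpha}$ norm at most $C\rho^{-2-\alpha}$, and the other two entries have sup norm at most $C\rho^{-2}$ and $C^\alpha$ seminorm at most $C\rho^{-2-\alpha}$.

**3.2 Lemma.** *Given $A$, $C_0$ and $\varepsilon>0$, there is a constant $C$, independent of $\rho$, with the following property. Suppose that $(g,q,b)$ is $(\rho,1)$-regular, $g_0\le g\le Ag_0$, $|\lambda|\le C_0$ and $\int\operatorname{tr}\mathrm{Ric}_\mu\,d\mu\le C_0$. Then one of the following holds.*

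(i) *There is a smooth $(\rho,C)$-regular direction $(h,0,0)$ with $0\le h\le g$ and $-\int\langle\mathrm{Ric}_\mu,h\rangle\,d\mu\ge\varepsilon/8$.*

(ii) *There is a pair $(\tilde g,\tilde\mu)$ of defect at most $\varepsilon$, with $\tilde g$ and $\tilde\mu$ within a factor $2$ of $g$ and $\mu$.*

*Proof.* All local estimates are made after dividing lengths by $\rho$. Then $g$ is uniformly bounded in $C^{2,\alpha}$ on unit balls. The Harnack and Schauder estimates for $\phi$ bound $df$ in $C^{1,\alpha}$, where $f=-2\log\phi$.

Run the Ricci–DeTurck flow with background $g_0$, together with the heat equation for $f$:
$$\partial_tg=-2\mathrm{Ric}+\mathrm{Lie}_Yg,\qquad\partial_tf=\Delta f+Yf .$$
Here $Y$ is the DeTurck vector field. By the standard short-time theory, the solution exists for a uniform rescaled time, with uniform parabolic $C^{2,\alpha}$ bounds on $g(t)$ and $f(t)-f(0)$. In particular, during rescaled time $\delta$ the metric and the measure $\mu(t)=e^{-f}d\mathrm{vol}$ change by factors $1+O(\delta)$.

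Under Ricci flow, both $\mathrm{Ric}$ and the Hessian of a solution of the heat equation satisfy the Lichnerowicz heat equation. So $E=\mathrm{Ric}_{\mu(t)}$ satisfies the linear equation $\partial_tE=\Delta_LE+\mathrm{Lie}_YE$.

Let $\delta$ be small, and suppose that the pair at time $\delta$, with its measure normalized, does not satisfy (ii). Then there is a smooth tensor $h(\delta)$ with $0\le h(\delta)\le g(\delta)$ and $-\int\langle E,h(\delta)\rangle\,d\mu(\delta)\ge\varepsilon/2$, in the original units. Solve the adjoint equation backwards from $h(\delta)$, so that this integral is constant in time. The adjoint equation has the form
$$-\partial_th=\Delta h+\nabla_Zh+\mathcal B(h),$$
where the vector field $Z$ and the endomorphism $\mathcal B$ are uniformly bounded in parabolic $C^\alpha$.

The maximum principle gives $-C_1\delta g\le h(0)\le(1+C_1\delta)g$, with $C_1$ independent of $\delta$. The Schauder estimates bound $h(0)$ in rescaled $C^{2,\alpha}$, by a constant depending on $\delta$ but not on the derivatives of $h(\delta)$. Put $h=(h(0)+C_1\delta g)/2$. Then
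$$-\int\langle\mathrm{Ric}_\mu,h\rangle\,d\mu\ge\varepsilon/4-C_0C_1\delta/2 ,$$
and (i) holds if $\delta$ was chosen small enough. ∎

*Proof of Proposition 3.1.* We consider triples together with finitely many sections $\eta_j$ and weights $t_j\ge0$ such that
$$q=\sum t_j\langle\nabla\eta_j,\nabla\eta_j\rangle,\qquad b\ge\sum t_j\Phi(\eta_j).$$
Put $\tau=\sum t_j$. We start from $(g_0,0,0)$, where $\lambda\ge4$, and increase the quantity $\lambda+\tau/\Lambda$. We stop as soon as $\tau\ge\Lambda$ or $\lambda\ge\Lambda+2$. Until then, $3\le\lambda\le\Lambda+2$.

Let $\varepsilon$ be given by Theorem 2.2 for $\theta=1/(100\Lambda)$, and put $\varepsilon_1=\min(\varepsilon/8,1/(2\Lambda))$. Suppose the current triple is $(\rho,1)$-regular and $g_0\le g\le Ag_0$. We claim that there is a $(\rho,C)$-regular direction, with $C$ independent of $\rho$, in which $\lambda+\tau/\Lambda$ has derivative at least $\varepsilon_1$. There are three cases.

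1. If $\int W\,d\mu\ge2$, shrink $b$ and all the weights, using the direction $(0,-q,-b)$. The derivative is $\int W\,d\mu-\tau/\Lambda\ge1$.

2. Otherwise Lemma 3.2 applies with $C_0=\Lambda+4$. In case (i), use $(h,0,0)$. The term $\langle q,h\rangle$ is nonnegative, so the derivative is at least $\varepsilon/8$.

3. In case (ii), Theorem 2.2 gives a section with $|\eta|\le1$ and $\int(|\nabla\eta|^2_g+\Phi(\eta))\,d\mu\le4\theta$. Put $\eta'=P_{\rho^2}\eta$, using the semigroup of $(g,\mu)$. This does not increase the energy, and $\|\eta'-\eta\|_2\le\|\nabla\eta\|_2$. Since $\Phi(\eta')\le2\Phi(\eta)+2|\eta'-\eta|^2$, we have $\int(|\nabla\eta'|^2+\Phi(\eta'))\,d\mu\le12\theta$. Add $\eta'$ as a new section, using $q'=\langle\nabla\eta',\nabla\eta'\rangle$ and a close smooth approximation $b'\ge\Phi(\eta')$. The derivative is at least $1/(2\Lambda)$. Regularity follows from Schauder estimates at scale $\rho$, applied to $\langle\eta',\xi\rangle$ for unit vectors $\xi$. These do not depend on the dimension of the representation.

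Now put $s_0=1+2\Lambda/\varepsilon_1$ and $A=e^{s_0}$, which fixes $C$. Consider any sequence of steps in these directions, each of length at most $1$ and of total length at most $s_0$. Along it we have $g_0\le g\le Ag_0$, and a step of length $s$ replaces $\rho$ by at worst $\rho e^{-Cs}$. So all triples and directions stay in fixed bounded subsets of $C^{2,\alpha}\times C^\alpha\times C^\alpha$.

These sets are precompact in $C^2\times C^0\times C^0$, where the simple eigenvalue $\lambda$ is continuously differentiable. Hence there is a fixed step length $s$ such that every step gains at least $\varepsilon_1s/2$. Since $\lambda+\tau/\Lambda\le\Lambda+3$ until we stop, we stop after finitely many steps, of total length at most $s_0$.

If $\lambda\ge\Lambda+2$, take $\eta=0$. Otherwise $\Lambda\le\tau\le2\Lambda$, so $\lambda\ge2$. In that case take $\eta=\bigoplus\sqrt{t_j/\tau}\,\eta_j$ and use (2.1). ∎

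The gradient of $\eta$ may still be large where $S$ is large. We correct this by passing to graphs. The method goes back to Schoen and Yau [SY]. Closely related graph deformations, which also preserve the weighted measure, are used in [O1], [O2] and [O3].

**3.3 Lemma.** *Let $F$ and $\omega>0$ be smooth functions on $(M,g,\mu)$. Let $h$ be a diffeomorphism from an open interval onto $\mathbb R$, with $h(0)=0$ and $\inf h'>0$. Then the equation*
$$\operatorname{div}V=h(v-F),\qquad V=\frac{\omega\nabla v}{\sqrt{1+\omega^2|\nabla v|^2}},$$
*has a smooth solution. With $H=h(v-F)$, it satisfies*
$$S(g+\omega^2dv^2,\mu)\ge S(g,\mu)+H^2+2\langle V,\nabla H\rangle-5|V|^2|\nabla\log\omega|^2 .$$

*Proof.* Give $M\times\mathbb R$ the metric $g+\omega^2dt^2$ and the measure $\mu\times dt$. Its weighted scalar curvature is $\bar S=S(g,\mu)-\beta^2$, where $\beta=|\nabla\log\omega|$.

Put $w=(1+\omega^2|\nabla v|^2)^{1/2}$ and $e=\omega^{-1}\partial_t$. The graph of $v$ has unit normal $\nu=V-e/w$ and weighted mean curvature $H=\operatorname{div}V$. Vertical translation has normal speed $J=\omega/w$. Let $\mathrm{II}$ be the second fundamental form, and let primes denote operators on the graph. The Jacobi equation reads
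$$J\langle V,\nabla H\rangle=-\mathcal L'J-\big(|\mathrm{II}|^2+\overline{\mathrm{Ric}}_\mu(\nu,\nu)\big)J .$$

For existence, deform $F$ linearly to $0$. At the extrema of $v-F$, the maximum principle bounds $H$, so $v-F$ stays in a compact subinterval of the domain of $h$. At a minimum of $J$, the Jacobi equation gives $h'|V|(|\nabla v|-|\nabla F|)\le C$. This bounds $J$ from below, and hence $|\nabla v|$ from above everywhere. The linearization is invertible because $h'>0$, so the continuity method applies.

By the Gauss equation, the graph with its induced weight has weighted scalar curvature $\bar S-2\overline{\mathrm{Ric}}_\mu(\nu,\nu)+H^2-|\mathrm{II}|^2$. Multiplying this weight by $J$ gives the measure $\mu$ and adds $-2\mathcal L'J/J+|\nabla'\log J|^2$. Hence
$$S(g+\omega^2dv^2,\mu)=S(g,\mu)+H^2+2\langle V,\nabla H\rangle+\big(|\mathrm{II}|^2+|\nabla'\log J|^2-\beta^2\big).$$
If $|V|\ge1/2$, the bracket is at least $-4|V|^2\beta^2$. In general, differentiating $1/w=-\langle e,\nu\rangle$ gives $|\nabla'(1/w)|\le|V|^2\beta+|V||\mathrm{II}|$. Also $(1-|V|^2)\beta^2\le|\nabla'\log\omega|^2\le\beta^2$. So the bracket is at least $-(1+w)^2|V|^2\beta^2$, and $(1+w)^2\le5$ when $|V|\le1/2$. ∎

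We use two special cases. In both, $v$ is $1/T$-Lipschitz for the new metric wherever $\omega\ge T$.

**(A)** Let $h(y)=Ky$, and suppose $5|\nabla\omega|^2\le K\omega$. Since $\langle V,\nabla v\rangle\ge|V|^2/\omega$, the function $S$ changes by at least $K^2(v-F)^2-K\omega|\nabla F|^2$.

**(B)** Let $\omega=T$ be constant, and suppose $|\nabla F|\le C$. Take $h(y)=c\tan(\pi y/2\delta_0)$ with $c=\pi C/\delta_0$. Then $|v-F|<\delta_0$, and $S$ decreases by at most $(\pi c/\delta_0)|\nabla F|$.

For a finite group $H$, let $\operatorname{rk}_pH$ be the maximum of $\dim\operatorname{Hom}(H',\mathbb F_p)$ over its subgroups $H'$. This number does not increase on passing to subgroups or quotients.

**3.4 Theorem (Margulis lemma for scalar curvature).** *Let $M^n$ be a closed connected manifold that admits positive scalar curvature, and let $\pi_1M\to G$ be a homomorphism to a finite group. For every $D>0$ there is a metric on $M$ with $-4\Delta+\mathrm{Scal}\ge1$ such that, for every open ball of radius $D$, the image of its fundamental group in $G$ has $\operatorname{rk}_p\le k(n,p)$.*

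*Proof.* Choose finitely many smooth functions $\vartheta_b,\vartheta_b'\colon M\to[0,1]$ with three properties. The interiors of the sets $\{\vartheta_b=1\}$ cover $M$. We have $\vartheta'_b=1$ on $\operatorname{supp}\vartheta_b$. Each $\operatorname{supp}\vartheta_b'$ lies in a contractible open set.

Choose $m$ such that every loop of $g_0$-length at most $3D$ can be cut into $m$ arcs, each lying in some $\{\vartheta_b=1\}$. Put $\delta=1/(10(m+1)|G|)$. Fix an embedding $(x_1,\dots,x_l)\colon M\to[-1,1]^l$, and put $x_0=1$. Choose $\delta_0<1/12$ such that any set on which all $x_j$ vary by at most $24\delta_0$ lies in a contractible subset of $M$. The constants $C$ below depend only on these choices. We shall take first $T$, then $K$, then $\Lambda$ large.

*First deformation.* Take $(g,\mu,\eta)$ from Proposition 3.1. Trivialize $X$ near $\operatorname{supp}\vartheta_b'$, and extend $\eta$ from there to a smooth vector-valued function $\eta_b$ on $M$. Apply (A) successively to all coordinates of all the $\eta_b$, with $\omega=T\vartheta_b'^2+\iota$ and $\iota>0$ very small.

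The metrics only increase, so the hypothesis of (A) holds once $K\ge20T\max_b|\nabla\vartheta_b'|^2_{g_0}$. For the same reason the total loss is at most $CKT|\nabla\eta|_g^2+1/2$. For large $\Lambda$ we obtain a metric $g'\ge g_0$ and vector-valued functions $v_b$ with
$$S(g',\mu)\ge\tfrac32+K^2e^2,\qquad e^2=\Phi(\eta)+\sum_b|v_b-\eta_b|^2 .$$
We regard $v_b$ as a local section over $\operatorname{supp}\vartheta_b$. There its derivative has operator norm at most $1/T$.

*Second deformation.* Let $\psi$ be the maximum, over all $b$ and $b'$, of the functions
$$\vartheta_b\vartheta_{b'}\min\big(1,|v_b-v_{b'}|/\delta\big),\qquad\vartheta_b\min\big(1,4(\tfrac12-a(v_b))_+\big).$$
Then $\psi+|\nabla\psi|_{g'}\le C\min(1,e+1/T)$. Choose a smooth $\tilde\psi$ with $|\tilde\psi-\psi|\le1/T$ that satisfies a bound of the same form. Apply (B) successively to $F_j=\tilde\psi x_j$ for $0\le j\le l$. The total loss is at most
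$$C(e+1/T)\le K^2e^2+\tfrac12 .$$
We obtain a metric $g''\ge g'$ with $S(g'',\mu)\ge1$, which implies $-4\Delta+\mathrm{Scal}\ge1$. For large $T$, each $F_j$ varies by at most $3\delta_0$ on every $g''$-ball $U$ of radius $D$.

*The fundamental group of a ball.* Suppose $\tilde\psi\ge1/2$ somewhere on $U$. Then $\tilde\psi\ge1/4$ on all of $U$, so each $x_j$ varies by at most $24\delta_0$. Thus $\pi_1U$ has trivial image.

Otherwise $\psi<1$ on $U$. Then on $U$ we have $a(v_b)>1/4$ wherever $\vartheta_b=1$, and $|v_b-v_{b'}|<\delta$ wherever $\vartheta_b=\vartheta_{b'}=1$. Let $y$ be the value of one such $v_b$ at the center of $U$. The group $\pi_1U$ is generated by loops in $U$ of length at most $3D$. Following the local sections along such a loop, we see that its holonomy moves $y$ by at most $(m+1)\delta+3D/T\le2(m+1)\delta$.

Every element of the image of $\pi_1U$ is a product of at most $|G|$ of these holonomies, so it moves $y$ by at most $1/5$. By averaging, the image fixes a vector within distance $1/5$ of $y$. Since $a(y)>1/4$, the image contains no large subgroup. ∎

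## 4. An obstruction to positive scalar curvature metrics

The next result is the closed case of [O1, Theorem 1.1], which rests on [O2].

**4.1 Theorem (OpenAI [O1]).** *For each $n\ge4$ there is a constant $C_n$ with the following property. Every closed connected Riemannian $n$-manifold with $-4\Delta+\mathrm{Scal}\ge1$, in the sense of quadratic forms, has a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $C_n$.*

Applied to an arbitrary metric, this says nothing about a finite fundamental group, since the whole manifold may have diameter less than $C_n$. Theorem 3.4 supplies a metric for which it does.

**4.2 Theorem.** *Let $M^n$, $n\ge4$, be a closed connected manifold that admits positive scalar curvature, and let $\pi_1M\to G$ be a homomorphism to a finite group. Then $M$ is a union of $n-1$ open sets such that, for each component of each of them, the image of its fundamental group in $G$ has $\operatorname{rk}_p\le k(n,p)$.*

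*Proof.* Apply Theorem 3.4 with $D=C_n+2$, and then Theorem 4.1. By compactness we may subdivide the complex so that preimages of open stars have diameter at most $C_n+1$. In the barycentric subdivision, the open stars of the barycenters of the $j$-simplices are pairwise disjoint. For $j=0,\dots,n-2$, take the preimage of their union. ∎

## 5. The conjecture for finite groups

It remains to find homology classes of finite groups that violate Theorem 4.2. Let $\Sigma$ be the closed oriented surface of genus two, and let $\Gamma=\pi_1\Sigma$.

**5.1 Lemma.** *There are a finite $p$-group $Q$, a surjection $\Gamma\to Q$ and a class $c\in H^2(Q;\mathbb F_p)$ with the following properties.*

(a) *$\langle c,[\Sigma]\rangle\ne0$.*

(b) *Let $U,U'$ be open subsets of a manifold mapping to $BQ$. If the fundamental group of every component of $U$ and of $U'$ has cyclic image in $Q$, then $c$ vanishes on $U\cup U'$.*

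*Proof.* Let $V=(\mathbb Z/p^2)^4$. Define a group $\tilde Q=V\times\Lambda^2(V/pV)$ by
$$(x,\xi)(y,\zeta)=\Big(x+y,\ \xi+\zeta+\sum_{i<j}x_iy_j\,e_i\wedge e_j\Big).$$
This group has exponent $p^2$, and its commutators are the elements $(0,x\wedge y)$. The elements with $x\in pV$ are central and have order dividing $p$.

Let $z=(0,e_1\wedge e_2+e_3\wedge e_4)$. Put $Q=\tilde Q/\langle z\rangle$, and let $c$ be the class of this central extension. Send the standard generators of $\Gamma$ to the elements $(e_i,0)$. The surface relator maps to $z$. So we obtain a surjection $\Gamma\to Q$ satisfying (a).

Two observations prepare for (b).

- If $g^p=h^p$ in $Q$, then any lifts satisfy $\tilde g^p=\tilde h^p$. Indeed, the lifts differ by an element lying over $pV$.
- If $y$ normalizes $\langle g\rangle$, then $\tilde y$ commutes with $\tilde g$. This is clear if $g$ lies over $pV$. Otherwise $\langle g\rangle$ injects into $V$, so $y$ commutes with $g$. Then $[\tilde y,\tilde g]$ is a decomposable multiple of $e_1\wedge e_2+e_3\wedge e_4$, and so it is zero.

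We can therefore lift all cyclic subgroups of $Q$ homomorphically to $\tilde Q$, compatibly with inclusion and conjugation. Lift a $p$-th power $g^p$ to $\tilde g^p$. For each remaining conjugacy class of cyclic subgroups, lift a generator of one representative arbitrarily, and extend by conjugation.

Consequently, a principal $Q$-bundle with cyclic holonomy has a preferred isomorphism class of lifts to $\tilde Q$, and this class is compatible with restriction. The preferred lifts over $U$ and $U'$ are thus isomorphic over each component of $U\cap U'$. They glue to a lift over $U\cup U'$, which proves (b). ∎

**5.2 Lemma.** *For every $k$, the map $\Gamma\to Q$ factors through a surjection onto a finite $p$-group $Q_k$ in which every subgroup with $\operatorname{rk}_p\le k$ has cyclic image in $Q$.*

*Proof.* Suppose not. In each finite $p$-quotient of $\Gamma$ lying over $Q$, consider the subgroups with $\operatorname{rk}_p\le k$ and noncyclic image in $Q$. These form an inverse system of nonempty finite sets. Its limit gives a closed subgroup $H$ of the pro-$p$ completion $\hat\Gamma$. This subgroup is not procyclic, and all its open subgroups are topologically generated by $k$ elements.

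The open subgroups of $\hat\Gamma$ are the pro-$p$ completions of the fundamental groups of the corresponding covers of $\Sigma$. These covers have unbounded genus, so $H$ is not open.

The group $H^2(-;\mathbb F_p)$ of an open subgroup injects into that of the corresponding surface. It therefore dies on restriction to any proper open subgroup, because the index is divisible by $p$. Passing to the limit gives $H^2(H;\mathbb F_p)=0$, so $H$ is a free pro-$p$ group [Se, I.4.2]. Its rank is at least two. By Schreier's formula, its open subgroups have unbounded rank, a contradiction. ∎

**5.3 Theorem.** *Let $n\ge4$, $m=\lfloor n/2\rfloor$ and $k=k(n,p)$. Let $M^n$ be a closed connected manifold with a homomorphism $\pi_1M\to(Q_k)^m$, and let $c_j\in H^2(M;\mathbb F_p)$ be the pullback of $c$ through the $j$-th factor. If $c_1\cdots c_m\ne0$, then $M$ has no metric of positive scalar curvature.*

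*Proof.* Suppose it has one, and take the $n-1\le2m$ open sets of Theorem 4.2. By Lemma 5.2, the fundamental group of each of their components has cyclic image in every factor $Q$. Group the sets into $m$ unions of at most two. By Lemma 5.1(b), $c_j$ vanishes on the $j$-th union. These unions cover $M$, so $c_1\cdots c_m=0$. ∎

*Proof of the Main Theorem.* If $n=2m$, put $N=\Sigma^m$ and $\pi=(Q_k)^m$. If $n=2m+1$, put $N=\Sigma^m\times S^1$ and $\pi=(Q_k)^m\times\mathbb Z/p$. Give $N$ a product stable framing. The evident map $\pi_1N\to\pi$ is onto. Framed surgery on circles turns $N$ into a stably framed manifold $M$ with $\pi_1M=\pi$, bordant to $N$ over $B\pi$.

Consider the class $c_1\cdots c_m$, multiplied by the generator of $H^1(\mathbb Z/p;\mathbb F_p)$ if $n$ is odd. It evaluates nontrivially on $[N]$, and hence on $[M]$. By Theorem 5.3, $M$ has no metric of positive scalar curvature.

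It remains to compute the index. The group $\Omega_2^{spin}(BQ_k)$ is finite, so the index of $\Sigma$ is a torsion element of $KO_2(\mathbb RQ_k)$. The algebra $\mathbb RQ_k$ is a product of matrix algebras over $\mathbb R$, $\mathbb C$ and $\mathbb H$, whose groups $KO_2$ are $\mathbb Z/2$, $\mathbb Z$ and $0$. So this index is the product of a class in $KO_0(\mathbb RQ_k)$ with the generator $\xi\in KO_2(\mathbb R)$. We have $\xi^2=0$, since $KO_4(\mathbb R)$ is torsion free. The index is multiplicative and $m\ge2$, so it vanishes for $N$. By bordism invariance, $\alpha(M,u)=0$. ∎

Rosenberg [Ro] conjectured that a manifold of dimension at least five with fundamental group of odd order has positive scalar curvature whenever its universal covering does. The Cancellation Conjecture [RS, 4.1] says that a spin manifold $M$ of dimension at least five has positive scalar curvature whenever $M\times B$ does.

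**5.4 Corollary.** *Rosenberg's odd order conjecture fails in every dimension $n\ge5$, for a $p$-group with $p$ any odd prime. The Cancellation Conjecture fails for a finite $p$-group with $p$ any prime.*

*Proof.* Let $M$ be as in the Main Theorem. Since $\alpha(M,u)=0$, we have $\alpha(\widetilde M)=0$. By Stolz's theorem for simply connected spin manifolds [St1], $\widetilde M$ has positive scalar curvature. This proves the first assertion. By [RS, Theorem 4.6], there is a least $j$ such that $M\times B^j$ has positive scalar curvature. We have $j\ge1$, and $M\times B^{j-1}$ proves the second assertion. ∎

Theorem 5.3 needs no spin structure. Taking the connected sum of $M$ with a simply connected non-spin manifold therefore gives examples with finite fundamental group and non-spin universal covering that have no metric of positive scalar curvature.

The groups $Q_k$ are nonabelian and come from a compactness argument, so we have no estimate for their order. The conjecture for finite abelian groups is not settled here, and neither is the question of how many Bott factors our examples require.
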